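\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The long-range $O(N)$ chain near its lower critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this work we study the critical point of the classical $O(N)$ chain with couplings $|x-y|^{-2+\eps}$, for every $N\ge2$ and every sufficiently small $\eps>0$. This is the setting of the expansion proposed by Kosterlitz in 1976, the long-range counterpart of the $2+\eps$ expansion of the nonlinear sigma model. We prove that the critical isotherm has exactly the non-classical exponent $\delta=(2-\eps)/\eps$, that the critical two-point function is of order $|x|^{-\eps}$, and that the critical block spins have non-Gaussian limits. The transition is continuous and occurs at $\beta_c\sim(N-1)/(\pi^2\eps)$. We also obtain the equation of state to leading order in $\eps$. The proof is a renormalization group argument which follows only the pressure in a constant field. It uses no cluster expansion and no Griffiths inequality.
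\end{abstract}

\tableofcontents

\section{Introduction}

Our aim is to describe rigorously the critical point of a ferromagnet with continuous symmetry just above its lower critical dimension. Fix $N\ge2$ and $s=1-\eps\in(0,1)$. We consider unit vectors $\sigma_x\in\R^N$, $x\in\Z$, with Boltzmann weight
\begin{equation}\label{model}
\exp\Big(\beta\sum_{x<y}\frac{\sigma_x\cdot\sigma_y}{|x-y|^{1+s}}+\beta h\sum_x\sigma_x^1\Big).
\end{equation}
The magnetization $m(\beta,h)$ is $\beta^{-1}$ times the right derivative of the pressure in $h$. We set $m^*(\beta)=m(\beta,0)$ and $\beta_c=\inf\{\beta:m^*(\beta)>0\}$.

For $s<1$ the chain orders at low temperature. This was proved by Kunz and Pfister for $N=2$ \cite{KP}, and by Fr\"ohlich, Israel, Lieb and Simon for all $N$ \cite{FILS}. For $s=1$ it never orders \cite{Simon}. Fisher, Ma and Nickel \cite{FMN} predicted that the critical point is not of mean-field type when $s>1/2$. Their value $s-1$ for the power in the two-point function gives, by hyperscaling, the critical isotherm $m\asymp h^{1/\delta}$ with $\delta=(1+s)/(1-s)$ instead of $\delta=3$. Kosterlitz \cite{Kos} observed that this critical point can be reached by an expansion in $\eps=1-s$ (see also \cite{BZL}), in the same way that the nearest-neighbour model is treated in $2+\eps$ dimensions \cite{Pol,BZ}. The expansion was carried to two loops in \cite{HZ,GiK}.

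Let us recall the physical argument. The field $\phi=\sqrt\beta\,\sigma$ has a quadratic energy with symbol close to $\pi|k|^s$. Suppose that its averages over blocks of length $\ell$ stay near a sphere of radius $R(\ell)$. Averaging out the $N-1$ transverse spin waves of wavelength $\ell$ shrinks this sphere, and the dimensionless quantity $u=\ell^\eps R^2$ should obey
\begin{equation}\label{heur}
\frac{du}{d\log\ell}=\eps u-\kappa,\qquad \kappa=\frac{N-1}{\pi^2},\qquad u(1)=\beta.
\end{equation}
This equation has an unstable fixed point at
\[
\beta_0=\frac\kappa\eps=\frac{N-1}{\pi^2\eps}.
\]
Since $\beta_0$ is large, the spin-wave approximation is consistent there at every scale.

Two things make this hard to prove. First, the critical trajectory has $R(\ell)\to0$, so there is no ordered state to expand around and the approximation must be renewed infinitely often. Second, the flow is unstable. Two coexisting states with almost the same $u$ at one scale could end up ordered and disordered respectively, so \eqref{heur} alone does not exclude a first-order transition.

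We now describe our results. In the next three displays, $o(1)$ denotes a quantity that tends to $0$ with $\eps$, \emph{uniformly} in $0<h\le1$ and $r\ge1$. For small $\eps$ we show in Theorem \ref{th_cont} that $m^*$ is continuous and that
\begin{equation}
\beta_c=(1+o(1))\,\frac{N-1}{\pi^2\eps}.
\end{equation}
At the critical point, Corollary \ref{cor_crit} gives
\begin{equation}\label{intro_exp}
m(\beta_c,h)=(1+o(1))\,h^{\eps/(2-\eps)},\qquad
\langle\sigma_0\cdot\sigma_r\rangle_{\beta_c}=(1+o(1))\,r^{-\eps}.
\end{equation}
By uniformity, these formulas determine the two exponents exactly for each fixed small $\eps$. The same corollary shows that no scaling limit of the critical block spin is Gaussian. Theorem \ref{th_scal} extends \eqref{intro_exp} to the whole ordered phase. Finally, for each $t>0$, Theorem \ref{th_eos} gives the equation of state
\begin{equation}\label{intro_eos}
m(t\beta_0,h)^2=\Big(1-\frac{1-h^\eps}{t}\Big)_++o(1).
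\end{equation}
For $t<1$ it displays the length scale $(1-t)^{-1/\eps}$, which is Kosterlitz's prediction $\nu\sim1/\eps$ with $\eps\to0$ taken first. We do not obtain $\nu$ at fixed $\eps$; see subsection \ref{sec_conj}.

To our knowledge, neither the value of $\delta$ nor the asymptotics of $\beta_c$ was known for any $N\ge2$. The infrared bound of \cite{FILS} gives $\beta_c\le(N+o(1))/(\pi^2\eps)$ and an upper bound on the two-point function. For $N\le4$, Spohn and Zwerger \cite{SZ} showed by a Simon--Lieb inequality that a two-point function smaller than a suitable multiple of $r^{-\eps}$ must decay like the coupling. Mean-field exponents for Ising chains with $s<1/2$ are proved in \cite{AF}. Non-classical exponents were obtained by Slade \cite{Slade} and by Lohmann, Slade and Wallace \cite{LSW} at the other end of the range, for weakly coupled $|\varphi|^4$ models with $s$ slightly above $1/2$. The analogue of our value of $\delta$ for long-range percolation is due to Hutchcroft \cite{Hut}. The works closest to ours concern hierarchical models, where the renormalization map is an exact local recursion. Gaw\c{e}dzki and Kupiainen \cite{GK} controlled such a flow of spheres, and Bleher and Major \cite{BM} constructed a low-temperature critical point near the marginal case.

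Our method does not construct an effective Hamiltonian. We cut the interaction off at range $\ell$ and follow only the pressure of the truncated chain in a constant field, on tori of length at least a fixed multiple of $\ell$. If this pressure is nearly affine in the field, the chessboard estimate freezes the longitudinal mode. The transverse modes are then squeezed between an infrared bound and a Ward identity, and this computes the pressure at the next scale. Coexistence is excluded at each scale by comparing two tori.

The ingredients are classical: chessboard estimates and Gaussian domination \cite{FSS,FILS}, Mermin's form of the Bogoliubov inequality \cite{Mermin}, comparison with mean-field theory by reflection positivity (as in \cite{BCC}), and the fact that periodic partition functions count phases (as in \cite{BK}). We prove the forms that we use. What is new is that they close into an induction on scales.

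The paper is organized as follows. Section \ref{sec_tools} collects these tools, and section \ref{sec_flow} establishes a discrete form of \eqref{heur}. Section \ref{sec_crit} treats the trajectories that leave the region of large $u$ and then proves the main theorems. Two elementary computations are left to the appendix.

\section{Reflection positivity and Ward identities}\label{sec_tools}

Throughout, $0<\eps\le1/4$ and scales $\ell$ are positive integers. The constants $c,C$, and those implied by $O(\cdot)$ and $\asymp$, depend only on $N$. A subscript indicates any further dependence.

\subsection{Spectral background}

We work on the torus $\Z/L\Z$, with momenta $k\in\frac{2\pi}L\Z\cap(-\pi,\pi]$, and write $\av_k=L^{-1}\sum_k$. A function of $k$ is identified with the corresponding convolution operator. For $\mu>0$ let
\[
\lambda(k)=2-2\cos k,\qquad z_\mu=2\cosh\mu-2,\qquad d_\mu=\frac{\lambda}{z_\mu+\lambda},
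\]
so that $\sum_{x\in\Z}e^{-\mu|x|}(1-\cos kx)=\coth(\mu/2)\,d_\mu(k)$. We call a symbol \emph{admissible} if it has the form $D=\int d_\mu\,\rho(d\mu)$, where $\rho$ is a positive measure with $\int(1+z_\mu)^{-1}\rho(d\mu)<\infty$. Then $D(k)=\sum_{x\ne0}J(x)(1-\cos kx)$ for summable couplings $J\ge0$. The couplings $|x|^{-1-s}$ correspond to
\[
D_*=\int d_\mu\,\rho_*(d\mu),\qquad \rho_*(d\mu)=\frac{\mu^s\coth(\mu/2)}{\Gamma(1+s)}\,d\mu.
\]
The chain truncated at range $\ell$ is described by
\[
D_\ell=\int_{\mu>1/\ell}d_\mu\,\rho_*(d\mu),\qquad a_\ell=\rho_*((0,1/\ell]),\qquad A_\ell=D_\ell+a_\ell.
\]
Clearly $D_\ell\le D_*\le A_\ell\le D_*+a_\ell$. The following estimates are proved in subsection \ref{app_kernel}.

\begin{proposition}\label{kernel}
We have $a_\ell\asymp\ell^{-s}$ and, for $|k|\le\pi$,
\begin{gather*}
D_*(k)\asymp|k|^s,\qquad D_*(k)=\pi|k|^s\big(1+O(\eps+|k|)\big),\qquad 1-d_{1/\ell}(k)\asymp(1+\ell|k|)^{-2},\\
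A_\ell(k)\asymp(|k|+1/\ell)^s,\qquad |D_\ell^{(j)}(k)|\le C(|k|+1/\ell)^{s-j}\quad(j=1,2).
\end{gather*}
Moreover $D_\ell(k)\ge c|k|^s$ when $|k|\ge1/\ell$.
\end{proposition}

For $L\ge\ell$, averages over $k$ of powers of $|k|+1/\ell$ are comparable to the corresponding integrals, and we use this without comment. By Poisson summation, a smooth periodic function $g$ satisfies $|\av_kg-\int g\,\frac{dk}{2\pi}|\le CL^{-2}\int|g''|$. Hence, for $\zeta\ge-\frac78a_\ell$,
\begin{equation}\label{riemann}
\Big|\av_k\log(A_\ell+\zeta)-\int_{-\pi}^\pi\log(A_\ell+\zeta)\frac{dk}{2\pi}\Big|\le\frac{C\ell}{L^2}.
\end{equation}

Let $\omega$ be the uniform probability measure on the sphere of radius $\sqrt\beta$ in $\R^N$. For admissible $D$ and $H\in\R$, define
\[
p_L(D,H)=\frac1L\log\int\exp\Big(-\frac12\ip\phi{D\phi}+H\sum_x\phi^1_x\Big)\prod_x\omega(d\phi_x).
\]
This function is even and convex in $H$. As $L\to\infty$ it converges to a limit $p(D,H)$. The convergence is uniform in $H$, because the usual subadditivity argument only removes couplings. In the associated Gibbs measure we write
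\[
M=\E\phi_0^1,\qquad S_i(k)=\frac1L\,\E\Big|\sum_xe^{ikx}\phi_x^i\Big|^2 .
\]
Up to an additive constant, the pressure of \eqref{model} is $p(D_*,H)$ with $H=\sqrt\beta\,h$. Its right derivative in $H$ is $\sqrt\beta\,m(\beta,h)$.

\subsection{Transfer operator and chessboard estimate}

Suppose first that $D=\sum_{i=1}^r\rho_id_{\mu_i}$ is a finite sum, and write $z_i=z_{\mu_i}$. On $L^2((\R^N)^r)$, let $\mathcal G$ be convolution with $\prod_i(e^{\mu_i}/2\pi)^{N/2}e^{-|Y_i|^2/2}$. For a finite measure $\alpha$ with compact support in $\R^N$, put
\[
T(\alpha)=\mathcal G^{1/2}V_\alpha\,\mathcal G^{1/2},\qquad
V_\alpha(Y)=\int\exp\Big(-\frac12\sum_i|\sqrt{z_i}\,Y_i-\sqrt{\rho_i}\,\phi|^2\Big)\alpha(d\phi).
\]
The operator $T(\alpha)$ is self-adjoint and of trace class, and it is nonnegative if $\alpha\ge0$. Since $\prod_k(z_\mu+\lambda(k))=e^{L\mu}(1-e^{-L\mu})^2$, a Gaussian integration gives
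\begin{equation}\label{trace}
Z(\alpha_1,\dots,\alpha_L):=\int e^{-\frac12\ip\phi{D\phi}}\prod_x\alpha_x(d\phi_x)
=\prod_i(1-e^{-L\mu_i})^N\,\Tr\big(T(\alpha_1)\cdots T(\alpha_L)\big).
\end{equation}
For positive measures $\alpha_x$, H\"older's inequality for traces yields the chessboard estimate
\begin{equation}\label{chess}
Z(\alpha_1,\dots,\alpha_L)\le\prod_xZ(\alpha_x,\dots,\alpha_x)^{1/L}.
\end{equation}
It extends to every admissible $D$ by approximation on a fixed torus.

\begin{proposition}\label{rp}
Let $D$ be admissible.
\begin{enumerate}
\item For all vectors $w_x\in\R^N$,
\begin{equation}\label{fields}
\int\exp\Big(-\frac12\ip\phi{D\phi}+\ip w\phi\Big)\prod_x\omega(d\phi_x)\le\exp\sum_xp_L(D,|w_x|).
\end{equation}
\item We have $S_i(k)\le1/D(k)$ for $k\ne0$. If $H>0$, then $S_2(k)\le1/(D(k)+H/M)$ for all $k$.
\item If $H=0$, then $\E\,\phi_0\cdot\phi_x$ is nonincreasing for $0\le x\le L/2$.
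\end{enumerate}
\end{proposition}

\begin{proof}
Let $\alpha_x$ be the image of $e^{w_x\cdot\phi}\omega(d\phi)$ under $\phi\mapsto\phi-v_x$. With $v=0$, \eqref{chess} is \eqref{fields}. Since $D$ kills constants, general $v$ and $w=He_1+g$ give
\[
\E\exp\Big(\ip{Dv+g}\phi-\frac12\ip v{Dv}\Big)\le\exp\sum_x\big(p_L(D,|He_1+g_x|)-p_L(D,H)\big).
\]
Expand to second order in $v$. The choice $g=0$ gives the first bound in (2). The choice of $v$ parallel to $e_2$ and $g=(H/M)v$ gives $\E\ip{(D+H/M)v}\phi^2\le\ip v{(D+H/M)v}$, which is the second bound.

For (3) we may assume that $D$ is a finite sum. Put $T=T(\omega)$ and $\Phi_i=T(\phi^i\omega)$. For $1\le x\le L-1$, the correlation equals $\sum_i\Tr(\Phi_iT^{x-1}\Phi_iT^{L-x-1})/\Tr T^L$. In an eigenbasis of $T\ge0$ one sees that this is convex in $x$. It is also symmetric about $L/2$ and bounded by the value at $x=0$.
\end{proof}

\subsection{Ward identity}

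We set
\[
\Delta_k(q)=\tfrac12D(q+k)+\tfrac12D(q-k)-D(q)=\sum_{x\neq0}J(x)(1-\cos kx)\cos qx.
\]
The last expression shows that $|\Delta_k(q)|\le D(k)$. If $D$ is a convex combination of symbols $D_\ell$, Proposition \ref{kernel} therefore gives
\begin{equation}\label{Delta}
|\Delta_k(q)|\le C|k|^s\ \text{ for all }q,\qquad|\Delta_k(q)|\le Ck^2|q|^{s-2}\ \text{ for }|q|\ge2|k|.
\end{equation}

\begin{proposition}\label{ward}(Bogoliubov inequality, see \cite{Mermin})
For $H>0$,
\[
S_2(k)\ge\frac{M^2}{HM+\av_q\,(S_1+S_2)(q)\,\Delta_k(q)}.
\]
\end{proposition}

\begin{proof}
Let $\mathcal E=\frac12\ip\phi{D\phi}-H\sum_x\phi^1_x$ and $\mathcal X=\sum_xe^{ikx}(\phi^1_x\,\partial/\partial\phi^2_x-\phi^2_x\,\partial/\partial\phi^1_x)$. Rotation invariance of $\omega$ gives $\E[\mathcal XF]=\E[F\,\mathcal X\mathcal E]$. For $F=\sum_xe^{-ikx}\phi_x^2$, the left side is $LM$. For $F=\overline{\mathcal X\mathcal E}$, the identity reads
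\[
\frac1L\E|\mathcal X\mathcal E|^2=HM+\sum_{x\ne0}J(x)(1-\cos kx)\,\E(\phi^1_0\phi^1_x+\phi^2_0\phi^2_x),
\]
which is the denominator in the statement. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A finite-size criterion}

The next result is the one that excludes coexistence. It turns a modest agreement between two tori into a very precise agreement between all larger ones.

\begin{proposition}\label{twotori}
Let $Q$ be a sufficiently large integer, depending only on $N$. If
\[
|p_{Q\ell}(D_\ell,H)-p_{2Q\ell}(D_\ell,H)|\le\frac1{100\,Q\ell},
\]
then $|p_L(D_\ell,H)-p(D_\ell,H)|\le Ce^{-Q/2}/\ell$ for all $L\ge Q^2\ell$.
\end{proposition}

\begin{proof}
In subsection \ref{app_disc} we construct a finite sum $D^\circ=\sum_i\rho_id_{\mu_i}$ such that
\begin{equation}\label{disc}
\sum_ie^{-Q\ell\mu_i}\le Ce^{-Q/2},\qquad|p_L(D^\circ,H)-p_L(D_\ell,H)|\le Ce^{-Q/2}/\ell\quad(L\ge\ell).
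\end{equation}
Let $t_1\ge t_2\ge\dots\ge0$ be the eigenvalues of its transfer operator $T(e^{H\phi^1}\omega)$. By \eqref{trace},
\[
p_L(D_\ell,H)=\frac1L\log\sum_jt_j^L+O(e^{-Q/2}/\ell)\qquad(L\ge Q\ell).
\]
The weights $\pi_j=t_j^{Q\ell}/\sum_it_i^{Q\ell}$ thus satisfy $-\log\sum_j\pi_j^2\le\frac1{50}+CQe^{-Q/2}\le\frac1{25}$. It follows that $\pi_1\ge\sum_j\pi_j^2\ge\frac{24}{25}$. For $L\ge Q^2\ell$ we get $\sum_{j\ge2}(t_j/t_1)^L\le24^{-Q}$, so $p_L(D_\ell,H)=\log t_1+O(e^{-Q/2}/\ell)$.
\end{proof}

\section{The renormalization group flow}\label{sec_flow}

\subsection{Defining the flow}

Each step multiplies the scale by a large integer $K$. We put $Q=\lceil\log^2K\rceil$ and assume from now on that
\begin{equation}\label{epsK}
\eps\log^2K\le1.
\end{equation}
In particular $K^\eps\le e$ and $a_{K\ell}/a_\ell\asymp1/K$. Given $\ell$ and $R>0$, we write
\[
a=a_\ell,\qquad u=\ell^\eps R^2,\qquad F_L(y)=p_L(D_\ell,yaR)-yaR^2.
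\]
Here $aR$ is the field that the removed couplings would exert if all spins were replaced by $Re_1$. Note that $aR^2\asymp u/\ell$.

We say that $\mathbf H(\ell,R)$ holds if there is a number $c_0$ such that, for all $L\ge Q\ell$,
\begin{align}
|F_L(y)-c_0|&\le C_1/\ell&&\text{for }\tfrac14\le y\le4,\tag{H1}\\
F_L(y)-c_0&\le\tfrac14(y-1)^2aR^2&&\text{for }y\ge4,\tag{H2}\\
|F_{Q\ell}(y)-F_{2Q\ell}(y)|&\le1/(100\,Q\ell)&&\text{for }\tfrac12\le y\le2.\tag{H3}
\end{align}
The constant $C_1$ will depend only on $N$. Condition (H1) says that the magnetization is close to $R$ over a wide range of fields. Condition (H2) rules out a competing state of larger magnetization, and (H3) is the hypothesis of Proposition \ref{twotori}.

The new radius is defined by
\begin{equation}\label{Rprime}
R'=\partial_Hp_{Q^2\ell}(D_\ell,aR)-\frac{\kappa\,\ell^{-\eps}\log K}{2R}.
\end{equation}
It involves only a finite torus, so it is a continuous function of $(\beta,R)$.

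\begin{theorem}\label{th_step}
There are $C_1$ and $K_0$, depending only on $N$, such that for each $K\ge K_0$ the following holds with some $u_0=u_0(N,K)$, uniformly in $\eps$ satisfying \eqref{epsK}.
\begin{enumerate}
\item If $\beta\ge u_0$, then $\mathbf H(1,\sqrt\beta)$ holds.
\item If $\mathbf H(\ell,R)$ holds and $u\ge u_0$, then $\mathbf H(K\ell,R')$ holds, $\frac9{10}R\le R'\le R$, and
\begin{equation}\label{flow}
R'^2=R^2-\ell^{-\eps}\big(\kappa\log K+O(1)\big).
\end{equation}
\end{enumerate}
\end{theorem}

The rest of this section is devoted to the proof. Until $C_1$ has been fixed, constants $C$ do not depend on it, while constants $C_K$ may.

\subsection{Mean-field bounds}

We call $B=\int(1-d_\mu)\,\rho(d\mu)$ an \emph{$\ell$-kernel} if $\rho$ is a finite positive measure on $(0,1/\ell]$. Its mass is $b=B(0)$. We have $0\le B\le b(1-d_{1/\ell})$, and the symbol $D_\ell+b-B$ is admissible. Adding the interaction $B$ to the truncated chain gives the pressure
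\[
P_L(B,H)=\frac1L\log\int e^{-\frac12\ip\phi{D_\ell\phi}+\frac12\ip\phi{B\phi}+H\sum\phi^1_x}\prod_x\omega(d\phi_x)
=p_L(D_\ell+b-B,H)+\frac{b\beta}2.
\]
Let $X$ be a centered Gaussian field on the torus, with $N$ independent components of covariance $B$, and let $\mathbf E$ denote expectation over $X$. For $\hat a>b$,
\begin{equation}\label{gauss}
\frac1L\log\mathbf E\exp\frac{\ip XX}{2\hat a}=-\frac N2\av_k\log\Big(1-\frac{B(k)}{\hat a}\Big)\le\frac N{2\ell}+\frac N{2L}\log\frac{\hat a}{\hat a-b}.
\end{equation}
Indeed $1-B/\hat a\ge d_{1/\ell}$, and $\prod_{k\ne0}d_\mu(k)^{-1}=\big(\frac{\sinh(L\mu/2)}{L\sinh(\mu/2)}\big)^2\le e^{L\mu}$.

Now put
\[
\psi=\phi-Re_1,\qquad \bar y=\frac{H+bR}{aR},\qquad\Psi_L(B,H)=P_L(B,H)-HR-\frac{bR^2}2.
\]
Expanding $\ip\phi{B\phi}$, we find
\begin{equation}\label{Psi}
\Psi_L(B,H)=F_L(\bar y)+\frac1L\log\E\,e^{\frac12\ip\psi{B\psi}},
\end{equation}
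where $\E$ is the Gibbs measure with symbol $D_\ell$ and field $\bar yaR$.

\begin{proposition}\label{meanfield}
Assume $\mathbf H(\ell,R)$. Let $B$ be an $\ell$-kernel, $H>0$ and $L\ge Q\ell$.
\begin{enumerate}
\item If $|\bar y-1|\le\frac1{10}$, then
\[
-\frac{C_1}\ell\le\Psi_L(B,H)-c_0\le\frac{C_1+N}\ell+\frac N{2L}\log\frac{\bar yaR}H.
\]
\item If $\bar y\ge1$ and $b<a$, then
\[
\Psi_L(B,H)-c_0\le\frac{C_1+N}\ell+(\bar y-1)^2aR^2+\frac N{2L}\log\frac a{a-b}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The lower bound follows from \eqref{Psi} and (H1). For $0\le y\le\frac14$, monotonicity of $p_L$ gives $F_L(y)\le F_L(\frac14)+(\frac14-y)aR^2$, and $\frac14-y\le\frac14(y-1)^2$. Together with (H1) and (H2), this shows that for all $y\ge0$,
\begin{equation}\label{global}
F_L(y)\le c_0+\frac{C_1}\ell+\frac{(y-1)^2}4\,aR^2\,\mathbf 1_{y\notin[1/4,4]}.
\end{equation}
Write $e^{\frac12\ip\psi{B\psi}}=\mathbf Ee^{\ip X\psi}$ in \eqref{Psi}, and apply \eqref{fields} with $w_x=\bar yaRe_1+X_x$. With $y_x=|w_x|/(aR)$, we obtain
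\[
e^{L\Psi_L(B,H)}\le\mathbf E\exp\sum_x\big(F_L(y_x)+R(|w_x|-w_x^1)\big).
\]
We also have the exact identity
\begin{equation}\label{ident}
0\le R(|w_x|-w_x^1)=\frac{|X_x|^2}{2\bar ya}-\frac{(y_x-\bar y)^2}{2\bar y}\,aR^2.
\end{equation}
In case (1), $\frac14(y-1)^2\le(y-\bar y)^2/(2\bar y)$ for $y\notin[\frac14,4]$. Each summand is therefore at most $c_0+C_1/\ell+|X_x|^2/(2\bar ya)$, and we use \eqref{gauss} with $\hat a=\bar ya$.

In case (2), we multiply the right side of \eqref{ident} by $\bar y\ge1$ and use $\frac14(y-1)^2\le\frac12(y-\bar y)^2+(\bar y-1)^2$. Each summand is then at most $c_0+C_1/\ell+(\bar y-1)^2aR^2+|X_x|^2/(2a)$, and we use \eqref{gauss} with $\hat a=a$.
\end{proof}

\subsection{The one-loop formula}

The error $1/\ell$ in Proposition \ref{meanfield} is too large, by a factor $K$, to give (H1) at the next scale. It is however small enough to freeze the longitudinal mode, and this lets us compute the error. We write $\ell'=K\ell$ and $a'=a_{\ell'}$. For the rest of this section, $B=A_\ell-A_{\ell'}$. This is an $\ell$-kernel of mass $b=a-a'$, and $D_\ell+b-B=D_{\ell'}$.

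\begin{proposition}\label{oneloop}
Assume $\mathbf H(\ell,R)$, with $K$ large and $u$ large depending on $K$. Let $\frac18\le y\le8$, $H=ya'R$, $\zeta=(y-1)a'$ and $L\ge Q\ell$. Then
\[
\Psi_L(B,H)=F_L(1+\zeta/a)+\Gamma_L(\zeta)+O_K\Big(\frac1{u\ell}\Big),\qquad
\Gamma_L(\zeta)=\frac{N-1}2\av_k\log\frac{A_\ell+\zeta}{A_{\ell'}+\zeta}.
\]
\end{proposition}

\begin{proof}
For $0\le t\le1$ put
\[
D^t=(1-t)D_\ell+tD_{\ell'},\qquad H_t=H+(1-t)bR,\qquad A^t=D^t+H_t/R=A_\ell+\zeta-tB.
\]
With $\bar k=|k|+1/\ell$, we have $A^t(k)\ge A_{\ell'}(k)/8\ge c_K\bar k^s$. The pair $(tB,H_t)$ has $\bar y=1+\zeta/a$ for every $t$. So \eqref{Psi} gives $\Psi_L(0,H_0)=F_L(1+\zeta/a)$ and
\begin{equation}\label{deriv}
\frac d{dt}\Psi_L(tB,H_t)=\frac1{2L}\E\ip{\psi^1}{B\psi^1}+\frac{N-1}2\av_kB(k)S_2(k),
\end{equation}
where $\E$, $M$ and $S_i$ now refer to the symbol $D^t$ and the field $H_t$.

\medskip\noindent\textbf{Step 1: the longitudinal mode.}
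Since $a'/a$ is small, Proposition \ref{meanfield}(1) applies to $(tB,H')$ whenever $|H'-H_t|\le a'R/16$. On this interval the convex function $p_L(D^t,H')-H'R$ therefore oscillates by at most $C_K/\ell$. It follows that
\begin{equation}\label{slope}
|\partial_Hp_L(D^t,H')-R|\le C_K\ell^{-\eps}/R\qquad\text{for }|H'-H_t|\le a'R/32.
\end{equation}
In particular $M=R(1+O_K(1/u))$.

Let $f$ be the periodization of $(1-e^{-1/\ell})e^{-x/\ell}\mathbf 1_{x\ge0}$. Then $\sum f=1$, $0\le f\le2/\ell$ and $|\hat f|^2=1-d_{1/\ell}$. Take $g=\pm c_KR\ell^\eps f$, with $c_K$ so small that $|g_x|\le a'R/32$. By \eqref{fields} and \eqref{slope},
\[
\log\E\,e^{\ip g{\psi^1}}\le\sum_x\big(p_L(D^t,H_t+g_x)-p_L(D^t,H_t)-Rg_x\big)\le C_K.
\]
This bounds the second moment of $\ip g{\psi^1}$. By translation invariance,
\begin{equation}\label{long}
\frac1L\E\ip{\psi^1}{(1-d_{1/\ell})\psi^1}=\E\ip f{\psi^1}^2\le\frac{C_K\ell^{-\eps}}u.
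\end{equation}
Since $B\le a(1-d_{1/\ell})$, the first term of \eqref{deriv} is $O_K(1/(u\ell))$.

\medskip\noindent\textbf{Step 2: the transverse modes.}
Proposition \ref{rp}(2) gives $S_2(k)\le(1+C_K/u)/A^t(k)$. For the lower bound, put $W(q)=S_1(q)+S_2(q)-LM^2\mathbf 1_{q=0}\ge0$. Since $\Delta_k(0)=D^t(k)$, Proposition \ref{ward} reads
\[
\frac1{S_2(k)}\le\frac{H_t}M+D^t(k)+\frac1{M^2}\av_qW(q)\Delta_k(q).
\]
By \eqref{long} and the upper bound on $S_2$, we have $\av_qW(q)\mathbf 1_{|q|\le1/\ell}\le C_K\ell^{-\eps}$. For $|q|>1/\ell$, Proposition \ref{rp}(2) gives $W(q)\le C|q|^{-s}$. Hence, by \eqref{Delta},
\[
\av_qW(q)|\Delta_k(q)|\le C_K\bar k^s\Big(\ell^{-\eps}+\int_{1/\ell}^{\bar k}\frac{dq}{q^s}+\bar k^{2-s}\int_{\bar k}^\infty\frac{dq}{q^2}\Big)\le C_K\bar k^s\ell^{-\eps}(\ell\bar k)^{1/2}.
\]
Thus $1/S_2(k)\le A^t(k)\big(1+C_K(\ell\bar k)^{1/2}/u\big)$. The two bounds together give
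\[
\Big|S_2(k)-\frac1{A^t(k)}\Big|\le\frac{C_K(\ell\bar k)^{1/2}}{u\,\bar k^s}.
\]
We multiply by $B(k)\le C\ell^{-s}(\ell\bar k)^{-2}$ and average over $k$. The right side of \eqref{deriv} then equals $\frac{N-1}2\av_kB/A^t+O_K(1/(u\ell))$. Integrating over $t$ proves the proposition.
\end{proof}

\subsection{Closing the induction}

\begin{proof}[Proof of Theorem \ref{th_step}]
We choose first $C_1$, then $K$, then $u_0$.

\medskip\noindent\textbf{Step 1: the initial scale.}
Let $\ell=1$, $R=\sqrt\beta$ and $c_0=-\frac{N-1}2\log\beta$. Dropping $\ip\phi{D_1\phi}\ge0$ leaves a product of one-site integrals, and gives $F_L(y)\le c_0+C$ for $y\ge\frac14$. Restricting every spin to $|\phi_x-Re_1|\le1$ gives $F_L(y)\ge c_0-C$ for $y\le4$. So (H1) holds if $C_1$ is large, and (H2) holds if $\beta$ is large.

For $L\in\{Q,2Q\}$, the exponent has a unique maximum, at $\phi\equiv Re_1$, with transverse Hessian $-(D_1+ya_1)$. Laplace's method gives
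\[
F_L(y)=c_0+c_N-\frac{N-1}2\av_k\log(D_1+ya_1)+o(1)\qquad(\beta\to\infty),
\]
uniformly in $\eps$ and $y\in[\frac12,2]$. By \eqref{riemann}, $|F_Q-F_{2Q}|\le C/Q^2+o(1)$. This gives (H3).

\medskip\noindent\textbf{Step 2: the old pressure is smooth.}
Assume $\mathbf H(\ell,R)$, and let $F=F_{Q^2\ell}$. By (H3) and Proposition \ref{twotori}, $F_L=F+O(e^{-Q/2}/\ell)$ on $[\frac12,2]$ for all $L\ge Q^2\ell$. By (H1) and convexity, $|F'(1)|\le3C_1/\ell$.

On the torus of length $Q^2\ell$, consider $\Sigma=aR\sum_x\psi^1_x$ in the field $yaR$, with $y\in[\frac12,2]$. Condition (H1) gives $\E e^{\pm\Sigma/4}\le e^{2C_1Q^2}$, so $\E\Sigma^2\le CC_1^2Q^4$. Therefore
\[
0\le F''(y)=\frac{\operatorname{Var}\Sigma}{Q^2\ell}\le\frac{CC_1^2Q^2}\ell.
\]
For $|\zeta|\le7a'$ we have $|\zeta/a|\le C/K$. Taylor's formula then gives
\begin{equation}\label{taylor}
|F(1+\zeta/a)-F(1)-F'(1)\zeta/a|\le\frac{CC_1^2Q^2}{K\ell'}\le\frac1{\ell'}
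\end{equation}
when $K$ is large in terms of $C_1$. This is the contraction in the argument.

\medskip\noindent\textbf{Step 3: the new pressure.}
Let $y,H,\zeta$ be as in Proposition \ref{oneloop}, and let $L\ge Q\ell'\ge Q^2\ell$. Write $\Gamma=\lim_L\Gamma_L$. Proposition \ref{oneloop}, Step 2 and \eqref{riemann} give
\begin{equation}\label{newp}
|\Psi_L(B,H)-F(1+\zeta/a)-\Gamma(\zeta)|\le\frac{Ce^{-Q/2}}\ell+\frac C{Q^2\ell'}+\frac{C_K}{u\ell}\le\frac1{200\,Q\ell'}.
\end{equation}
Next,
\[
\Gamma'(\zeta)=-\frac{N-1}2\int_{-\pi}^\pi\Big(\frac1{A_{\ell'}+\zeta}-\frac1{A_\ell+\zeta}\Big)\frac{dk}{2\pi}.
\]
For $|k|\ge1/\ell$ the integrand is at most $C\ell^{-s}(\ell k)^{-2}|k|^{-2s}$, which contributes $O(\ell^{-\eps})$. So does the second fraction on $|k|\le1/\ell$, and so does the first on $|k|\le1/\ell'$. On $1/\ell'\le|k|\le1/\ell$, Proposition \ref{kernel} gives
\[
\frac1{A_{\ell'}+\zeta}=\frac{1+O(\eps+|k|+(\ell'|k|)^{-s})}{\pi|k|^s}.
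\]
Using \eqref{epsK}, we find $\Gamma'(\zeta)=-\frac12\ell^{-\eps}(\kappa\log K+O(1))$. Since $a'\ell^{-\eps}\le C/\ell'$,
\begin{equation}\label{Gamma}
\Gamma(\zeta)=\Gamma(0)-\tfrac12\zeta\kappa\ell^{-\eps}\log K+O(1/\ell').
\end{equation}

Recall that $\zeta=H/R-a'$, and that $\Psi_L(B,H)$ differs from $p_L(D_{\ell'},H)-HR$ by a constant independent of $L$ and $H$. Definition \eqref{Rprime} says that
\begin{equation}\label{Rprime2}
R'=R+\frac{F'(1)}{aR}-\frac{\kappa\ell^{-\eps}\log K}{2R}.
\end{equation}
Combining \eqref{taylor}, \eqref{newp} and \eqref{Gamma}, we obtain a number $c_0'$ such that
\begin{equation}\label{newH1}
|p_L(D_{\ell'},H)-HR'-c_0'|\le C/\ell'\qquad\big(\tfrac18a'R\le H\le8a'R,\ L\ge Q\ell'\big).
\end{equation}
The constant here does not depend on $C_1$ or $K$. We fix $C_1$ larger than it and than the constant of Step 1.

Since $|F'(1)|/a\le C\ell^{-\eps}$, squaring \eqref{Rprime2} gives \eqref{flow} for large $u$. It also shows that $\frac9{10}R\le R'\le R$ for large $K$ and $u$. Now \eqref{newH1} is (H1) for $(\ell',R')$, and \eqref{newp} gives (H3).

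\medskip\noindent\textbf{Step 4: large fields.}
Let $\tilde F_L$ be the function associated with $(\ell',R')$, and let $y\ge4$. The field $H=ya'R'$ has $0\le\bar y-1\le(y-1)a'/a$. We apply Proposition \ref{meanfield}(2) at this field, and the lower bound of Proposition \ref{meanfield}(1) at the field $a'R'$. This gives
\[
\tilde F_L(y)-\tilde F_L(1)\le\frac{C_K}\ell+(y-1)^2\frac{a'^2R^2}a+(y-1)a'R'(R-R').
\]
We have $a'R'(R-R')\le C_K/\ell$, $\tilde F_L(1)\le c_0'+C_1/\ell'$, and $1/\ell\le C_Ka'R^2/u$. Hence
\[
\tilde F_L(y)-c_0'\le(y-1)^2a'R'^2\Big(\frac{2a'}a+\frac{C_K}u\Big),
\]
which is (H2) for large $K$ and $u$.
\end{proof}

\section{The critical point}\label{sec_crit}

\subsection{A criterion for the absence of order}

Theorem \ref{th_step} stops applying when $u$ falls below $u_0$. The next result shows that such trajectories belong to the disordered phase. The proof repeats the Mermin--Wagner argument at every scale.

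\begin{proposition}\label{disorder}
For every $C_*\ge1$ there is $\eps_1>0$ with the following property. Let $\eps\le\eps_1$ and $\beta>0$. If, for some $\ell$,
\begin{equation}\label{D}
p(D_\ell,H)-p(D_\ell,0)\le\frac{H^2}{3a_\ell}+\frac{C_*}\ell\qquad\text{for all }H\ge0,
\end{equation}
then $m^*(\beta)=0$.
\end{proposition}

\begin{proof}
In this proof $C'$ and $C_2$ depend only on $N$ and $C_*$. Let $K_1$ be a large integer depending on $N$ and $C_*$, and choose $\eps_1$ so that $K_1^{\eps_1}\le2$. Put $\ell'=K_1\ell$, $a=a_\ell$ and $a'=a_{\ell'}$.

Let $B$ be an $\ell$-kernel of mass at most $\frac{11}{10}a$. Write $e^{\frac12\ip\phi{B\phi}}=\mathbf Ee^{\ip X\phi}$ and apply \eqref{fields} with $w=He_1+X$. We use \eqref{D}, the uniform convergence of $p_L$, the inequality
\[
\frac{|He_1+X_x|^2}{3a}\le\frac{2H^2}a+\frac{2|X_x|^2}{5a},
\]
and \eqref{gauss} with $\hat a=\frac54a$. For $P=\lim_LP_L$ and $H\ge0$ we get
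\begin{equation}\label{D2}
0\le P(B,H)-p(D_\ell,0)\le\frac{2H^2}a+\frac{C_*+N}\ell.
\end{equation}

Take $D=D_{\ell'}$ or $D=D_*$. Both have the form $D_\ell+b-B$ with $b\le a$. Let $0<H\le H_1:=\sqrt{a/\ell}$, and put $U=\av_k(1-d_{1/\ell})\sum_iS_i(k)$. The function $t\mapsto P_L(B+t(1-d_{1/\ell}),H)$ is convex, with derivative $U/2$ at $0$. Comparing $t=0$ and $t=a/10$ by \eqref{D2}, we find for large $L$
\begin{equation}\label{D3}
M^2\le U\le C_2^2\,\ell^{-\eps}.
\end{equation}
For $D=D_*$ this gives $\sqrt\beta\,m^*\le C_2\ell^{-\eps/2}$. It therefore suffices to prove \eqref{D} at the scale $\ell'$ and to iterate.

Let $D=D_{\ell'}$ and $H_2=3C_2a'\ell^{-\eps/2}$, which is less than $H_1$ for large $K_1$. Consider the field $H_2$ and momenta $1/\ell'\le|k|\le1/\ell$. Split the sum in Proposition \ref{ward} at $|q|=2/\ell$. By \eqref{Delta}, \eqref{D3} and Proposition \ref{rp}(2), the denominator there is at most
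\[
H_2M+C|k|^sU+Ck^2\ell\le C'|k|^s\ell^{-\eps}.
\]
Summing the resulting lower bound on $S_2(k)$ over these momenta gives $U\ge M^2\log K_1/C'$. With \eqref{D3}, this yields $M^2\le C'\ell^{-\eps}/\log K_1$ at the field $H_2$.

Since $M$ increases with $H$, the difference $p(D_{\ell'},H)-p(D_{\ell'},0)$ is at most
\[
\begin{array}{ll}
C'a'\ell^{-\eps}(\log K_1)^{-1/2}\le1/\ell'&\text{for }H\le H_2,\\[2pt]
C_2\ell^{-\eps/2}H\le H^2/(3a')&\text{for }H_2\le H\le H_1,\\[2pt]
(2+C_*+N)H^2/a\le H^2/(3a')&\text{for }H\ge H_1,
\end{array}
\]
provided $K_1$ is large. The second line uses \eqref{D3} and the third uses \eqref{D2}. This proves \eqref{D} at the scale $\ell'$.
\end{proof}

\subsection{Location and continuity of the transition}

\begin{theorem}\label{th_cont}
For every $N\ge2$ and $\theta\in(0,1)$ there is $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. The function $m^*$ is continuous on $(0,\infty)$. It vanishes for $\beta\le(1-\theta)\beta_0$ and is positive for $\beta\ge(1+\theta)\beta_0$. In particular $|\beta_c/\beta_0-1|\le\theta$ and $m^*(\beta_c)=0$.
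\end{theorem}

\begin{proof}
We choose $K$ so large that $\vartheta=1/\log K$ is small compared with $\theta$. We enlarge $u_0$ so that $u_0\ge K^2$. We then take $\eps$ so small that \eqref{epsK} holds, that $\beta_0\ge4u_0$, and that Proposition \ref{disorder} applies with the constant $C_*=Cu_0$ found in Step 2.

\medskip\noindent\textbf{Step 1: the trajectories.}
Put $\ell_n=K^n$, $R_0=\sqrt\beta$ and $u^{(n)}=\ell_n^\eps R_n^2$. Define $R_{n+1}$ from $R_n$ by \eqref{Rprime} as long as $u^{(n)}\ge u_0$. Let $\tau\le\infty$ be the first $n$ with $u^{(n)}<u_0$. If $\beta\ge u_0$, then $\mathbf H(\ell_n,R_n)$ holds and $u^{(n)}\ge u_0/2$ for all finite $n\le\tau$.

By \eqref{epsK}, $\kappa\log K=(1+O(\vartheta))\beta_0(1-K^{-\eps})$. Summing \eqref{flow} therefore gives
\begin{equation}\label{sum}
R_n^2-R_{n'}^2=(1+O(\vartheta))\,\beta_0\,(\ell_n^{-\eps}-\ell_{n'}^{-\eps})\qquad(n\le n'\le\tau).
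\end{equation}
We may assume that this $O(\vartheta)$ is at most $\theta/2$ in absolute value. If $\tau=\infty$, then $R_n$ decreases to a limit $R_\infty$, and
\begin{equation}\label{Rinf}
R_n^2=R_\infty^2+(1+O(\vartheta))\,\beta_0\ell_n^{-\eps}.
\end{equation}
In this case $u^{(n)}\ge2u_0$ for all $n$, and $\beta>(1-\theta)\beta_0$. Conversely, suppose that $u^{(n)}\ge(1+\theta)\beta_0$ for some $n\le\tau$. Then \eqref{sum} gives $R_{n'}^2\ge\frac\theta2\beta_0\ell_n^{-\eps}+\beta_0\ell_{n'}^{-\eps}$ for $n\le n'\le\tau$, so that $\tau=\infty$ and $R_\infty>0$.

\medskip\noindent\textbf{Step 2: if $\tau<\infty$, then $m^*=0$.}
If $\tau=0$, then $\beta<u_0$ and $p(D_1,H)-p(D_1,0)\le\sqrt\beta H\le H^2/(3a_1)+a_1u_0$. Otherwise take $\ell=\ell_\tau$ and $R=R_\tau$, so that $aR^2\le Cu_0/\ell$. Convexity and (H1) give
\[
p(D_\ell,0)\ge2p(D_\ell,aR)-p(D_\ell,2aR)\ge c_0-3C_1/\ell.
\]
On the other hand, \eqref{global} gives
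\[
p(D_\ell,H)\le c_0+\frac{C_1}\ell+\frac{(H+aR)^2}{4a}\le c_0+\frac{C_1}\ell+\frac{H^2}{3a}+aR^2.
\]
In both cases \eqref{D} holds with $C_*=Cu_0$.

\medskip\noindent\textbf{Step 3: the full chain.}
Let $\beta\ge u_0$ and $n\le\tau$, and write $\ell=\ell_n$, $R=R_n$. The symbol $B_*=A_\ell-D_*$ is an $\ell$-kernel of mass $a$, and $D_\ell+a-B_*=D_*$. Let $L\to\infty$ in Proposition \ref{meanfield}(1), and use continuity at $H=0$. We get
\begin{equation}\label{full}
p(D_*,H)-p(D_*,0)=HR_n+O(1/\ell_n)\qquad(0\le H\le2H_n),
\end{equation}
where now $H_n=a_{\ell_n}R_n/20$. We have $cH_n/K\le H_{n+1}\le H_n$ for $n<\tau$. By convexity,
\begin{equation}\label{mag}
\sqrt\beta\,m(\beta,h)=R_n\big(1+O(K/u^{(n)})\big)\qquad\text{for }cH_n/K\le\sqrt\beta\,h\le H_n.
\end{equation}
If $\tau=\infty$, we let $n\to\infty$. Either $R_\infty=0$ or $u^{(n)}\to\infty$, and in both cases $\sqrt\beta\,m^*=R_\infty$. With Steps 1 and 2, this proves the statements on the vanishing and positivity of $m^*$.

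\medskip\noindent\textbf{Step 4: continuity.}
By induction, the set $I_n=\{\beta:\tau\ge n\}$ is closed in $(0,\infty)$, and $R_n$ is continuous on it. Hence $I=\{\beta:\tau=\infty\}$ is closed. Each point of $I$ is interior to every $I_n$, because $u^{(j)}\ge2u_0$ there for all $j$.

The set $\mathcal O=\{m^*>0\}$ is contained in $I$. If $\beta\in\mathcal O$, then $u^{(n)}>2\beta_0$ for some $n$. This inequality persists near $\beta$, so $\mathcal O$ is open by Step 1. It follows that
\begin{equation}\label{betac}
\beta_c=\inf\mathcal O\in I\setminus\mathcal O.
\end{equation}
On $\mathcal O$, \eqref{Rinf} shows that $\beta m^{*2}$ is a uniform limit of continuous functions. Finally, $m^*$ is an infimum of difference quotients of the pressure, so it is upper semicontinuous. It is therefore also continuous wherever it vanishes.
\end{proof}

\subsection{Critical exponents and equation of state}

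We denote by $\langle\cdot\rangle_\beta$ any infinite-volume limit of the zero-field Gibbs measures of \eqref{model} on tori, with periodized couplings. We write $\bar\sigma_r=r^{-1}\sum_{x=1}^r\sigma_x$.

\begin{theorem}\label{th_scal}
For every $N\ge2$ and $\theta\in(0,1)$ there is $\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. Suppose that $\beta=\beta_c$ or $m^*(\beta)>0$, and put
\[
g(r)=m^*(\beta)^2+\frac{\beta_0}\beta\,r^{-\eps}.
\]
Then, for all $0<h\le1$ and all integers $r\ge1$, with $m=m(\beta,h)$,
\[
\bigg|\frac{m^2}{g\big((m/h)^{1/s}\big)}-1\bigg|\le\theta,\qquad
\bigg|\frac{\langle\sigma_0\cdot\sigma_r\rangle_\beta}{g(r)}-1\bigg|\le\theta,\qquad
\bigg\langle\Big(\frac{|\bar\sigma_r|}{\sqrt{g(r)}}-1\Big)^2\bigg\rangle_\beta\le\theta.
\]
\end{theorem}

\begin{proof}
We keep the parameters of the previous proof. By \eqref{betac} we have $\tau=\infty$, and $u^{(n)}\ge K^2$ for all $n$. By \eqref{Rinf} and \eqref{epsK},
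\begin{equation}\label{gR}
\beta g(r)=(1+O(\vartheta))R_n^2\qquad\text{whenever }|\log(r/\ell_n)|\le C\log K.
\end{equation}

\medskip\noindent\textbf{Step 1: the magnetization.}
If $H_{n+1}\le\sqrt\beta h\le H_n$, then \eqref{mag} gives $\beta m^2=(1+O(1/K))R_n^2$. In particular $c\ell_n^s\le m/h\le CK\ell_n^s$, and the first claim follows from \eqref{gR}. If $\sqrt\beta h\ge H_0$, then $c\le h\le1$, and $m=1+O(1/K)$ by monotonicity in $h$. We then use \eqref{gR} with $n=0$.

\medskip\noindent\textbf{Step 2: the two-point function.}
Choose $n$ with $\ell_n\le r<\ell_{n+1}$, and write $\ell=\ell_n$, $R=R_n$, $u=u^{(n)}$. Let $G(x)=\beta\langle\sigma_0\cdot\sigma_x\rangle_\beta=\int\cos(kx)\,S(dk)$. By Proposition \ref{rp}, $G$ is nonincreasing on $x\ge0$, and $S$ has density at most $C|k|^{-s}$ away from $k=0$.

By Proposition \ref{meanfield}(1) and continuity at $H=0$, we have $\lim_L\Psi_L((1+t)B_*,0)=c_0+O(1/\ell)$ for $|t|\le\frac1{20}$. These functions of $t$ are convex. Their derivatives at $t=0$ therefore satisfy, in the limit,
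\begin{equation}\label{BS}
\int\frac{B_*(k)}a\,S(dk)=R^2+O(\ell^{-\eps}).
\end{equation}
Let $\chi(k)$ be one of the three functions
\[
\frac1r\sum_{x=0}^{r-1}\cos kx,\qquad\frac1r\sum_{x=r}^{2r-1}\cos kx,\qquad\Big|\frac1r\sum_{x=1}^re^{ikx}\Big|^2.
\]
Since $0\le1-B_*/a\le D_*/a$ and $B_*/a\le1-d_{1/\ell}$, we have
\[
|\chi(k)-B_*(k)/a|\le C\min\big((r|k|)^s,\,1,\,(\ell|k|)^{-1}\big).
\]
This vanishes at $k=0$, and its integral against $|k|^{-s}dk$ is $O(\ell^{-\eps}\log K)$. So \eqref{BS} gives $\int\chi\,dS=(1+O(1/K))R^2$. By monotonicity, $G(r)$ lies between the integrals of the first two functions. With \eqref{gR}, this proves the second claim.

\medskip\noindent\textbf{Step 3: the block spin.}
Put $Y=\sqrt\beta\,\bar\sigma_r/R$. The third choice of $\chi$ gives $\langle|Y|^2\rangle_\beta=1+O(1/K)$. Apply \eqref{fields} with the field $2H_ne_1$ on $\{1,\dots,r\}$ and zero elsewhere. By \eqref{full} and Markov's inequality, for $t>0$,
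\[
\mathbb P(Y^1\ge1+t)\le\exp(Cr/\ell-2trH_nR)\le\exp(CK-cut).
\]
The law of $Y$ is rotation invariant, so
\[
\mathbb P(|Y|\ge1+2t)\le C\min(t,1)^{-(N-1)/2}\exp(CK-cut).
\]
Using this for $t\ge K^{-1/2}$, with $u\ge K^2$, we obtain $\langle(|Y|^2-1)_+\rangle_\beta=O(K^{-1/2})$. Together with the estimate on the mean, this gives
\[
\big\langle(|Y|-1)^2\big\rangle_\beta\le\big\langle\big||Y|^2-1\big|\big\rangle_\beta=O(K^{-1/2}).
\]
The third claim now follows from \eqref{gR}.
\end{proof}

\begin{corollary}\label{cor_crit}(Critical exponents)
For every $N\ge2$ and $\theta\in(0,1)$ there is $\eps_0>0$ such that, for $0<\eps\le\eps_0$, $0<h\le1$ and $r\ge1$,
\[
\Big|\frac{m(\beta_c,h)}{h^{\eps/(2-\eps)}}-1\Big|\le\theta,\qquad
\big|r^\eps\langle\sigma_0\cdot\sigma_r\rangle_{\beta_c}-1\big|\le\theta,\qquad
\big\langle(r^{\eps/2}|\bar\sigma_r|-1)^2\big\rangle_{\beta_c}\le\theta.
\]
In particular, for every sufficiently small $\eps$ we have $\delta=(1+s)/(1-s)$. The laws of $r^{\eps/2}\bar\sigma_r$ at $\beta_c$ are tight, and none of their limit points is Gaussian.
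\end{corollary}

\begin{proof}
Apply Theorems \ref{th_cont} and \ref{th_scal} with a smaller $\theta$. Since $m^*(\beta_c)=0$, we have $g(r)=(1+O(\theta))r^{-\eps}$. The first estimate of Theorem \ref{th_scal} becomes $m^{2+\eps/s}=(1+O(\theta))h^{\eps/s}$, and $\eps/(2s+\eps)=\eps/(2-\eps)$. This gives the three bounds.

The third bound implies tightness. A limit point $Z$ is rotation invariant and satisfies $\E(|Z|-1)^2\le\theta$. A rotation invariant Gaussian vector is a multiple $tZ_0$ of a standard one, and $\E(t|Z_0|-1)^2\ge1-(\E|Z_0|)^2/N>0$ for all $t\ge0$. For small $\theta$ the two inequalities are incompatible.
\end{proof}

The last result covers both sides of the transition.

\begin{theorem}\label{th_eos}(Equation of state)
For every $N\ge2$ and $t>0$,
\[
\lim_{\eps\to0}\ \sup_{0<h\le1}\Big|m(t\beta_0,h)^2-\Big(1-\frac{1-h^\eps}t\Big)_+\Big|=0.
\]
\end{theorem}

\begin{proof}
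Fix $K$ and let $\eps\to0$, so that $\beta=t\beta_0\ge u_0$. Let $n\le\tau$ and $cH_n/K\le\sqrt\beta h\le H_n$. By \eqref{mag} and \eqref{sum},
\[
m^2=1-\frac{1-\ell_n^{-\eps}}t+O_t(\vartheta).
\]
We have $\frac12u_0\ell_n^{-\eps}\le R_n^2\le\beta$, and $\eps\log\beta\to0$. The definition of $H_n$ thus gives $\eps\log h=-(1+O(\eps))\,\eps\log\ell_n+o(1)$. Hence $h^\eps=\ell_n^{-\eps}+o(1)$, uniformly in $n$, and the formula holds for these fields with error $O_t(\vartheta)+o(1)$.

Both sides of the formula are nondecreasing in $h$ and lie in $[0,1]$. At $\sqrt\beta h=H_0$ they are within $O_t(\vartheta)+o(1)$ of $1$. If $\tau<\infty$, they are as close to $0$ at $\sqrt\beta h=H_\tau$, because $R_\tau^2/\beta\le u_0/\beta\to0$. This covers the remaining fields. Finally we let $K\to\infty$.
\end{proof}

\subsection{Conjectured thermal exponent}\label{sec_conj}

The proof of Corollary \ref{cor_crit} applies at every point of the compact set $I\setminus\mathcal O$. This set lies in $[(1-\theta)\beta_0,(1+\theta)\beta_0]$, but we have not shown that it is a single point. The obstacle is that the error in \eqref{flow} is additive, so it does not tell us how fast two very close trajectories separate. For the same reason, the following part of the prediction of \cite{Kos,GiK} remains open.

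\begin{conjecture}
For small $\eps$, we have $I\setminus\mathcal O=\{\beta_c\}$ and $m^*(\beta)\asymp_\eps(\beta-\beta_c)^{\eps\nu/2}$ as $\beta\downarrow\beta_c$, where $1/\nu=\eps+\eps^2/(N-1)+O(\eps^3)$.
\end{conjecture}

\section{Appendix}

\subsection{Estimates on the kernels}\label{app_kernel}

We prove Proposition \ref{kernel}. The density of $\rho_*$ is comparable to $\mu^{s-1}+\mu^s$, which gives $a_\ell\asymp\ell^{-s}$. The estimate on $1-d_{1/\ell}$ follows from $\lambda\asymp k^2$ and $z_{1/\ell}\asymp\ell^{-2}$.

The function $|t|^{-1-s}(1-\cos t)$ has bounded variation on $\R$, uniformly in $s\in[\frac34,1)$, and its integral is $\pi+O(\eps)$. Since $|k|^{-s}D_*(k)$ is a Riemann sum of this function with mesh $|k|$, we get the expansion of $D_*$ and the upper bound $D_*\le C|k|^s$.

For $|k|<\mu\le2|k|$ we have $d_\mu(k)\ge c$, and this interval has $\rho_*$-mass at least $c|k|^s$. This gives the lower bounds on $D_*$ and $D_\ell$. The estimate on $A_\ell$ follows from $\max(D_*,a_\ell)\le A_\ell\le D_*+a_\ell$.

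Finally, $\lambda'^2\le4\lambda$ and $|\lambda''|\le2$. Hence
\[
|d_\mu'(k)|\le\frac{C|k|z_\mu}{(z_\mu+\lambda)^2},\qquad|d_\mu''(k)|\le\frac{Cz_\mu}{(z_\mu+\lambda)^2}.
\]
The bounds on the derivatives of $D_\ell$ follow, since
\[
\int_{\mu>1/\ell}\frac{z_\mu\,\rho_*(d\mu)}{(z_\mu+\lambda)^2}\le C+C\int_{1/\ell}^1\frac{\mu^{1+s}\,d\mu}{(\mu+|k|)^4}\le C(|k|+1/\ell)^{s-2}.
\]

\subsection{Reduction to finitely many modes}\label{app_disc}

We construct the symbol $D^\circ$ of \eqref{disc}. Put
\[
\mu_0=1/\ell,\qquad\delta_i=\ell^{-1}e^{-Q\ell\mu_i/2},\qquad\mu_{i+1}=\mu_i+\delta_i.
\]
Then $\mu_i\to\infty$. For large $Q$ we have $Q\ell\delta_i\le1$, so $\mu$, $\sinh\mu$ and $e^{-Q\ell\mu/2}$ vary by bounded factors on each interval $(\mu_i,\mu_{i+1}]$. In particular
\[
\sum_ie^{-Q\ell\mu_i}=\ell\sum_i\delta_ie^{-Q\ell\mu_i/2}\le C\ell\int_{1/\ell}^\infty e^{-Q\ell\mu/2}d\mu\le Ce^{-Q/2}.
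\]

Let $\rho_i=\rho_*((\mu_i,\mu_{i+1}])$ and $\tilde D=\sum_i\rho_id_{\mu_i}$. This symbol is admissible, and $\tilde D\ge D_\ell$. We interpolate linearly between the two symbols and use Proposition \ref{rp}(2). Both symbols vanish at $k=0$, so
\begin{equation}\label{lip}
|p_L(\tilde D,H)-p_L(D_\ell,H)|\le\frac N{2L}\sum_{k\ne0}\frac{\tilde D(k)-D_\ell(k)}{D_\ell(k)}.
\end{equation}
For $\mu\in(\mu_i,\mu_{i+1}]$ we have
\[
d_{\mu_i}-d_\mu=d_\mu\,\frac{z_\mu-z_{\mu_i}}{z_{\mu_i}+\lambda},\qquad
z_\mu-z_{\mu_i}\le C\delta_i\sinh\mu_i,\qquad
\av_k\frac1{z_{\mu_i}+\lambda}=\frac{\coth(L\mu_i/2)}{2\sinh\mu_i}.
\]
Let $\tilde\mu=\min(\mu,1)$. Restricting the integral that defines $D_\ell$ to $(\tilde\mu,2\tilde\mu]$ shows that $D_\ell\ge c\tilde\mu^sd_\mu$. For $L\ge\ell$, the right side of \eqref{lip} is therefore at most
\[
\frac C\ell\int_{1/\ell}^\infty e^{-Q\ell\mu/2}(1+\mu^{-s})\,\rho_*(d\mu)\le\frac C\ell\int_1^\infty te^{-Qt/2}dt\le\frac{Ce^{-Q/2}}\ell.
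\]

The series defining $\tilde D$ converges uniformly. Replacing it by a partial sum $D^\circ$ changes $p_L$ by at most $\frac\beta2\|\tilde D-D^\circ\|_\infty$, which is less than $e^{-Q/2}/\ell$ if we keep enough terms. This proves \eqref{disc}.

\end{document}
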